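# Solitary gravity waves with compactly supported vorticity: deep water, subcritical speeds and arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, finite-energy, two-dimensional solitary water waves without surface tension and with compactly supported vorticity. They exist at every speed in infinite depth, and at every noncritical speed in finite depth, including all subcritical speeds. They can be asymmetric. In deep water every function in $H^2(\mathbb R)$ is the limiting shape of a family of small solitary waves.

## 1. Introduction

### The problem

Fix gravity $g>0$, a speed $c>0$ and a depth $0<d\le\infty$. Put $\kappa=g/c^2$, and let $1/d=0$ if $d=\infty$. We identify $\mathbb R^2$ with $\mathbb C$.

A **solitary wave** consists of a surface $\eta\in H^\infty(\mathbb R)$ with $\eta>-d$, the domain $\Omega=\{-d<y<\eta(x)\}$, and functions $\psi\in C^\infty(\overline\Omega)$ and $Q\in C_c^\infty(\Omega)$ such that

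$$
\begin{aligned}
&\omega:=-\Delta\psi\in C_c^\infty(\Omega),\qquad \omega\nabla\psi=\nabla Q,\\
&\psi=0\ \text{ and }\ |\nabla\psi|^2+2\kappa\eta=1\quad\text{on }y=\eta(x),\\
&\psi=-d\quad\text{on }y=-d\quad(\text{if }d<\infty),\\
&\nabla\psi-e_2\in L^2(\Omega),\qquad \nabla\psi\to e_2\ \text{ at infinity}.
\end{aligned}\tag{1}
$$

The velocity $c(\psi_y,-\psi_x)$ and the pressure $c^2\big(\frac12(1-|\nabla\psi|^2)-\kappa y-Q\big)$ then solve the steady Euler equations with gravity, and the pressure vanishes on the surface. This is a finite-energy wave moving at speed $c$ into still water. The function $Q$ is the deficit of the Bernoulli head. The wave is *nontrivial* if $\eta\not\equiv0$.

### Previous results

**Deep water.** There are no irrotational solitary gravity waves. This is due to Hur [10] and, under weaker hypotheses, to Ifrim and Tataru [11]. Lokharu and Nilsson [16] recently treated three dimensions. Rowan and Wan [17] showed that solitary waves do exist with constant vorticity. Their background current is unbounded and has infinite energy.

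Chen, Walsh and Wheeler [2] found necessary conditions on deep-water waves with localized vorticity, with or without surface tension. The known examples require surface tension (Shatah–Walsh–Zeng [18], [2], Le [14]) or zero gravity (Crowdy [5]). See [6, 7, 19, 22] for further capillary–gravity constructions.

**Finite depth.** Kozlov, Lokharu and Wheeler [13] proved that unidirectional solitary gravity waves, with any vorticity, are supercritical. They are therefore symmetric with a single crest, by Craig–Sternberg [4] and Hur [9]. Chen, Varholm, Walsh and Wheeler [3] constructed symmetric pure gravity solitary waves carrying a point vortex or a hollow vortex, for supercritical speeds $c^2>gd$. The subcritical waves of Slease, Walsh and Zhong [19] need strong surface tension.

**Asymmetry.** Kozlov and Lokharu [12] found non-symmetric steady waves on shear flows with critical layers. Wang, Yan and Zhou [23] recently constructed asymmetric periodic waves in finite depth, using a constant background vorticity in the pure gravity case. They discuss the solitary case in an appendix.

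To my knowledge, it was unknown whether any pure gravity solitary wave with localized vorticity exists when $c^2<gd$, and in particular in deep water.

### New results

**Theorem A.** Let $g,c>0$ and $0<d\le\infty$. A nontrivial solitary wave with $Q\ge0$ exists if and only if $c^2\ne gd$. When $c^2\neq gd$, there are such waves with $\|\eta\|_{H^2}$ arbitrarily small whose surface has no vertical axis of symmetry.

In fact the shape can be prescribed. Put $\chi_r(x)=(1-x^2/r^2)_+^4$.

**Theorem B.** Let $c^2\ne gd$ and $h\in H^2(\mathbb R)$.

1. If $d=\infty$, there are solitary waves $\eta_t$ with $Q\ge0$, defined for all small $t>0$, such that $t^{-1}\eta_t\to h$ in $H^2$ as $t\to0$.
2. If $d<\infty$ and $\theta>0$, there is $A\in\mathbb R$ with the following property. For every sufficiently large $r$, and then every sufficiently small $t>0$, there is a solitary wave with $Q\geq0$ and
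$$\|t^{-1}\eta-h-A\chi_r\|_{H^2}<\theta .$$

So in finite depth any shape is approximated on any bounded interval, up to a vertical shift. Our flows contain closed streamlines, so there is no conflict with [13]. We make no claim about stability, or about $c^2=gd$ without the sign condition on $Q$.

### Method

Rowan and Wan [17] got around deep-water nonexistence by adding vorticity. We follow them in writing one real nonlocal equation for the surface in holomorphic coordinates. Both constructions rescale so that the limit is an explicit nondegenerate travelling wave, and then perturb in the space $\{U:\langle\alpha\rangle U\in H^2\}$. Their limit is the Benjamin–Ono soliton. Ours is a collection of tight Helmholtz vortex pairs, or *dipoles*. The observation that a tight pair can be both weak and fast is used in [3], for a vortex and its image in the bed.

Two obstacles are absent from [17]. First, when $c^2<gd$ the linear operator has a resonance, so the wakes of the dipoles must cancel exactly. Cancellation of wakes by interference is classical in linear theory. Second, no dipole may feel a horizontal force.

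The main new ingredient is Proposition 2, which meets both requirements. Two nearby dipoles exert no singular horizontal force on each other when the line joining them is inclined at $30^\circ$. A zigzag chain of very weak dipoles at this angle can therefore transmit forces of order one while having almost no effect on the surface.

### Conventions

We write $\hat f(\xi)=\int f(\alpha)e^{-i\xi\alpha}d\alpha$. A zero of a $C^1$ map between Banach spaces is **regular** if the derivative there is onto and has finite-dimensional kernel. We use two consequences of the implicit function theorem.

* If the map is jointly $C^1$ in a parameter, a regular zero continues to nearby regular zeros for all nearby values of the parameter.
* If some equations have invertible derivative with respect to some unknowns, these may be eliminated. A zero is regular exactly when it is regular for the remaining system.

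Until the last paragraph of Section 6 we assume $\kappa\ne1/d$.

## 2. The surface equation

### Holomorphic coordinates

Let $S=\{\zeta=\alpha+i\beta:-d<\beta<0\}$ and
$$
s(\xi,\beta)=\frac{\sinh\xi(\beta+d)}{\sinh\xi d}\quad(d<\infty),\qquad s(\xi,\beta)=e^{|\xi|\beta}\quad(d=\infty).
$$
Let $T$ be the Fourier multiplier with symbol $T(\xi)=s_\beta(\xi,0)$, which equals $\xi\coth\xi d$ or $|\xi|$. We use the spaces of real functions
$$
X=\{U:\langle\alpha\rangle U\in H^2\},\qquad Y=\{f:\langle\alpha\rangle f\in L^2,\ \langle\alpha\rangle^2f'\in L^2\}.
$$

For $U\in X$, let $\tilde U$ be the harmonic function on $S$ with Fourier transform $s(\xi,\beta)\hat U(\xi)$. Let $W_U$ be holomorphic with $\operatorname{Im}W_U=\tilde U$ and $\operatorname{Re}W_U(0)=0$, and put $Z(\zeta)=\zeta+W_U(\zeta)$. Then $W_U'=\tilde U_\beta+i\tilde U_\alpha$, which equals $TU+iU'$ on $\mathbb R$.

Since $0\le s\le1$ and $0\le s_\beta\le T$, the function $W_U'$ is continuous on $\overline S$, tends to zero at infinity, and is bounded by $C\|U\|_{H^2}$. It is also uniformly in $L^2$ on horizontal lines.

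We only consider $U$ so small that $|W_U'|\le\frac12$. Then $Z$ is a bi-Lipschitz conformal map of the convex set $S$ onto $\Omega=\{-d<y<\eta(x)\}$, where
$$\eta(\operatorname{Re}Z(\alpha))=U(\alpha).\tag{2}$$

The Dirichlet Green function of $S$ is
$$
G(\zeta,\zeta')=\log\left|\frac{\sinh\frac{\pi}{2d}(\zeta-\overline{\zeta'})}{\sinh\frac{\pi}{2d}(\zeta-\zeta')}\right|\quad(d<\infty),\qquad G(\zeta,\zeta')=\log\left|\frac{\zeta-\overline{\zeta'}}{\zeta-\zeta'}\right|\quad(d=\infty).
$$
Write $G=-\log|\zeta-\zeta'|+R(\zeta,\zeta')$, with $R$ smooth on $S\times S$.

For $p=x+iy\in S$ put $P(\alpha,p)=-\partial_\beta G(\alpha,p)$. By the explicit formulas, $p\mapsto P(\cdot,p)$ is smooth from $S$ into $Y$ and into every $H^m$. Its Fourier transform is $2\pi s(\xi,y)e^{-i\xi x}$. Set
$$
b_p=\partial_yP(\cdot,p),\qquad \hat b_p(\xi)=2\pi s_\beta(\xi,y)e^{-i\xi x}.\tag{3}
$$

Suppose that $\psi\circ Z$ vanishes on $\mathbb R$ and has $\beta$-derivative $1+b$ there. The Bernoulli condition in (1) then reads
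$$(1+b)^2=(1-2\kappa U)|Z'|^2\quad\text{on }\mathbb R.\tag{4}$$
Equivalently,
$$
(T-\kappa)U=\mathcal N(U,b):=b+\tfrac12b^2+2\kappa U\,TU-\tfrac12(1-2\kappa U)\big((TU)^2+U'^2\big).
$$
This plays the role of the Babenko equation in [17].

The polynomial map $\mathcal N:X\times Y\to Y$ is smooth. Indeed, the symbol $T$ is Lipschitz, so $U$, $U'$ and $TU$ lie in $\{f:\langle\alpha\rangle f\in H^1\}$. This space contains $Y$, and multiplication maps two of its elements boundedly into $Y$.

### The resonance

The symbol $T$ is even and increases from $1/d$ to $\infty$ on $[0,\infty)$.

* If $\kappa>1/d$ (the *resonant case*), $T-\kappa$ has exactly two zeros $\pm k$, with $k>0$, and they are simple. Define the *wake* $\mathcal Wf=\hat f(k)\in\mathbb C$. Fix a real even $\vartheta\in C_c^\infty(-k/2,k/2)$ with $\vartheta(0)=1$, and put
$$\widehat{\Pi f}(\xi)=\hat f(k)\vartheta(\xi-k)+\overline{\hat f(k)}\,\vartheta(\xi+k).$$
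* If $\kappa<1/d$, let $\Pi=0$ and let $\mathcal W$ be the map to the zero vector space.

**Lemma 1.** The formula $\widehat{Lf}=(\hat f-\widehat{\Pi f})/(T-\kappa)$ defines a bounded operator $L:Y\to X$.

*Proof.* We must bound $\langle\xi\rangle^2\widehat{Lf}$ and $\langle\xi\rangle^2\partial_\xi\widehat{Lf}$ in $L^2$. For $f\in Y$ we have $\hat f\in H^1$ and $\xi\hat f\in H^2$. In particular $\langle\xi\rangle\hat f$ and $\langle\xi\rangle\partial_\xi\hat f$ lie in $L^2$.

Away from $\pm k$, the function $(T-\kappa)^{-1}$ and its derivative are $O(\langle\xi\rangle^{-1})$, which gives the bound there. Near $k$, the numerator $\phi=\hat f-\widehat{\Pi f}$ is in $H^2$ and vanishes at $k$. Hence
$$\frac{\phi(\xi)}{\xi-k}=\int_0^1\phi'(k+t(\xi-k))\,dt$$
is locally in $H^1$, by Minkowski's inequality. The same holds near $-k$. ∎

Consequently (4) follows from
$$U=L\mathcal N(U,b),\qquad \mathcal W\mathcal N(U,b)=0.\tag{5}$$

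## 3. Balanced configurations of dipoles

For $p=x+iy$ and $p'=x'+iy'$ in $S$, define
$$
J(p,p')=\operatorname{p.v.}\!\int_{\mathbb R}\frac{s_\beta(\xi,y)s_\beta(\xi,y')\cos\xi(x-x')}{T(\xi)-\kappa}\,d\xi,\qquad K=\partial_y\partial_{y'}G+J .
$$
The numerator is smooth in $\xi$ near $\pm k$. It decays exponentially in $\xi$, with all its derivatives in $p,p'$, locally uniformly. So $J$ is smooth on $S\times S$. Thus $K$ is symmetric and
$$K(p,p')=\operatorname{Re}(p-p')^{-2}+B(p,p'),\qquad B\in C^\infty(S\times S).\tag{6}$$

Given distinct points $p_j=x_j+iy_j\in S$ and masses $\mu_j>0$, for $0\le j\le n$, put
$$E=\sum_{j<l}\mu_j\mu_lK(p_j,p_l).$$
Call the configuration **balanced** if it is a regular zero of
$$
(p,\mu)\longmapsto\Big(\partial_{x_1}E,\dots,\partial_{x_n}E,\ \sum_j\mu_j\mathcal Wb_{p_j}\Big).\tag{7}
$$

**Proposition 2.** Let $\ell>0$, and let $V_0,\dots,V_I\in S$ satisfy $V_{m+1}-V_m=\ell(1\pm i/\sqrt3)$, with any choice of signs. Suppose that the real-linear map $M\mapsto\sum_m M_m\mathcal Wb_{V_m}$ is onto and vanishes at some $M^*\in(0,\infty)^{I+1}$. Then there is a sequence of balanced configurations, in a fixed compact subset of $S$, such that
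$$\sum_j\mu_j\delta_{p_j}\rightharpoonup\sum_mM_m^*\delta_{V_m}.$$

*Proof.* **Step 1: the chain.** Let $N$ be large, $\tau=N^{-1/5}$ and $n=IN$. Divide each edge $[V_m,V_{m+1}]$ into $N$ equal parts, obtaining points $p_0^0,\dots,p_n^0$. Give the vertices the masses $\mu_{mN}=M_m$. Give all other points, which we call *light*, the mass $\tau/N$. Their total mass is at most $I\tau$.

The vector $M$ ranges over a fixed closed ball about $M^*$ in $(0,\infty)^{I+1}$. Constants below are independent of $N$ and $M$.

We have $\operatorname{Re}(x+iy)^{-2}=y^{-2}\varphi(x/|y|)$, where
$$
\varphi(t)=\frac{t^2-1}{(t^2+1)^2},\qquad\varphi'(\sqrt3)=0,\qquad\varphi''(\sqrt3)=-\frac3{16}.
$$
Fix $\theta_0\in(0,\frac12]$ such that $-\frac14\le\varphi''(t)\le-\frac18$ whenever $|t/\sqrt3-1|\le\theta_0$. Move the points horizontally, $p_j=p_j^0+v_j$, with $v$ in the compact convex set
$$\mathcal K=\{v\in\mathbb R^{n+1}:v_0=0,\ |v_{j+1}-v_j|\le\theta_0\ell/N\}.$$
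On $\mathcal K$ we have $|p_j-p_l|\ge\ell|j-l|/(2N)$, and the points stay in a fixed compact subset of $S$.

Write $j\sim l$ if $j<l$ and $p_j^0,p_l^0$ lie on a common closed edge. For $h\in\mathbb R^{n+1}$ with $h_0=0$, set
$$\|h\|^2=\sum_{j\sim l}\mu_j\mu_l\frac{N^4(h_j-h_l)^2}{(j-l)^4}.$$
Keeping only neighbouring pairs, and using Cauchy–Schwarz and $N^{-1/2}=\tau^{5/2}$, we get
$$
\sum_j(h_{j+1}-h_j)^2\le\frac{\|h\|^2}{\tau^2N^2},\qquad\max_j|h_j|\le C\tau^{3/2}\|h\|.\tag{8}
$$
Keeping only the pairs that contain a given vertex $mN$, we get
$$
\sum_{0<|a|<N}\frac{g_a^2}{a^4}\le\frac{C\|h\|^2}{\tau N^3},\qquad g_a:=|h_{mN+a}-h_{mN}|.\tag{9}
$$
Indices outside $[0,n]$ are omitted.

**Step 2: estimates.** Using (6), split $E=E_0+E_1+E_2$ as follows. Derivatives are taken with respect to $v\in\mathcal K$.

Let $E_0$ consist of the terms $\mu_j\mu_l\operatorname{Re}(p_j-p_l)^{-2}$ with $j\sim l$. For such a pair, $|y_j-y_l|=\ell(l-j)/(\sqrt3N)$. The argument $t$ of $\varphi$ equals $\sqrt3$ at $v=0$, and satisfies $|t/\sqrt3-1|\le\theta_0$ on $\mathcal K$. So each term is critical at $v=0$, and
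$$C^{-1}\|h\|^2\le-D^2E_0[h,h]\le C\|h\|^2,\tag{10}$$
with the comparison holding term by term.

Let $E_1$ consist of the singular terms for two light points on adjacent edges. Their indices are $mN+a$ and $mN-a'$ with $0<a,a'<N$. For $r=1,2$, the contribution of the vertex $mN$ to the $r$-th derivative of $E_1$ in the direction $h$ is at most
$$
C\frac{\tau^2}{N^2}\sum_{a,a'}\frac{N^{2+r}(g_a+g_{-a'})^r}{(a+a')^{2+r}}\le C\tau^2N^r\sum_{0<|a|<N}\frac{g_a^r}{|a|^{1+r}}.
$$
Now
$$\sum \frac{g_a}{a^2}\le(2N)^{1/2}\Big(\sum \frac{g_a^2}{a^4}\Big)^{1/2},\qquad \sum \frac{g_a^2}{|a|^3}\le N\sum \frac{g_a^2}{a^4}.$$
By (9),
$$|DE_1[h]|\le C\tau^{3/2}\|h\|,\qquad|D^2E_1[h,h]|\le C\tau\|h\|^2.\tag{11}$$

The remainder $E_2$ consists of all the $B$ terms, and of singular terms with $|j-l|>N$, for which $|p_j-p_l|\ge\ell/2$. These kernels have uniformly bounded derivatives, and the total mass is bounded. By (8),
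$$|DE_2[h]|\le C\tau^{3/2}\|h\|,\qquad|D^2E_2[h,h]|\le C\tau^3\|h\|^2.\tag{12}$$
The same bounds hold for any partial sum of the terms of $E_2$.

**Step 3: balancing the forces.** For large $N$, (10)–(12) give $-D^2E[h,h]\ge C^{-1}\|h\|^2$ on $\mathcal K$, and $|DE(0)[h]|\le C\tau^{3/2}\|h\|$. So $E$ has a unique maximizer $v=v(M)$ in $\mathcal K$, and
$$0\le E(v)-E(0)\le C\tau^{3/2}\|v\|-(2C)^{-1}\|v\|^2 .$$
Hence $\|v\|\le C\tau^{3/2}$. By (8),
$$|v_{j+1}-v_j|\le C\tau^{1/2}/N<\theta_0\ell/N,\qquad \max_j|v_j|\le C\tau^3.$$
Thus $v$ is an interior critical point with invertible Hessian, and it depends smoothly on $M$.

**Step 4: cancelling the wake.** The function $M_m\partial_{M_m}E$ is the sum of the terms of $E_0$ and $E_2$ that involve the vertex $mN$. By the termwise form of (10), Cauchy–Schwarz and (12),
$$|\partial_{M_m}DE(v)[h]|\le C\|v\|\|h\|+C\tau^{3/2}\|h\|\le C\tau^{3/2}\|h\|.$$
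Differentiate $DE(v(M))=0$ in $M_m$ and test with $h=\partial_{M_m}v$. This gives $\|\partial_{M_m}v\|\le C\tau^{3/2}$, so $\max_j|\partial_{M_m}v_j|\le C\tau^3$.

Therefore, as $N\to\infty$, the map
$$M\mapsto\sum_j\mu_j\mathcal Wb_{p_j^0+v_j(M)}$$
converges in $C^1$ to the surjective linear map in the hypothesis. Restrict it to an affine subspace through $M^*$ on which the limit is bijective. The contraction principle then gives zeros $M^N\to M^*$ at which its derivative is onto.

Since $D^2E$ is invertible, these give regular zeros of (7). The weak convergence follows from $M^N\to M^*$, $\max_j|v_j|\to0$ and $I\tau\to0$. ∎

## 4. From dipoles to point vortices

We index $2(n+1)$ vortices by $\nu=(j,\pm)$, with positions $\zeta_\nu\in S$ and strengths $\gamma_\nu$. The stream function $\psi\circ Z=\beta+\sum_\nu\gamma_\nu G(\cdot,\zeta_\nu)$ has
$$b=-\sum_\nu\gamma_\nu P(\cdot,\zeta_\nu).\tag{13}$$
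The Kirchhoff–Routh function [15] is
$$
H=\sum_\nu\gamma_\nu\operatorname{Im}\zeta_\nu+\frac12\sum_{\nu\ne\nu'}\gamma_\nu\gamma_{\nu'}G(\zeta_\nu,\zeta_{\nu'})+\frac12\sum_\nu\gamma_\nu^2\big(R(\zeta_\nu,\zeta_\nu)+\log|Z'(\zeta_\nu)|\big).
$$
Let $\mathcal F_\nu=\nabla_{\zeta_\nu}H$, with $U$ held fixed. We impose all the equilibrium equations but one:
$$
\begin{aligned}
&\mathcal F_j^+-\mathcal F_j^-=0,\qquad e_2\cdot(\mathcal F_j^++\mathcal F_j^-)=0&&(0\le j\le n),\\
&e_1\cdot(\mathcal F_j^++\mathcal F_j^-)=0&&(1\le j\le n).
\end{aligned}\tag{14}
$$
The omitted equation will follow from conservation of momentum.

**Proposition 3.** Given a balanced configuration, for every small $\varepsilon>0$ the system (5), (14), with $b$ given by (13), has a regular zero $(U,\zeta,\gamma)$. The $\zeta_\nu$ are distinct, the $\gamma_\nu$ are nonzero, $\|b\|_Y=O(\varepsilon^2)$, and
$$\varepsilon^{-2}U\to L\sum_j\mu_jb_{p_j}\quad\text{in }X\quad\text{as }\varepsilon\to0.$$

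*Proof.* For $\varepsilon>0$ make the invertible linear change of unknowns
$$
U=\varepsilon^2u,\qquad\zeta_j^\pm=p_j\pm\varepsilon q_j,\qquad\gamma_j^\pm=\mp\varepsilon a_j+\varepsilon^4\sigma_j,
$$
and work where $a_j>0$ and $q_j\ne0$. For smooth $\phi$, put
$$
\Lambda_j\phi=\varepsilon^{-2}\sum_\pm\gamma_j^\pm\phi(\zeta_j^\pm)=-a_j\int_{-1}^1q_j\cdot\nabla\phi(p_j+t\varepsilon q_j)\,dt+\varepsilon^2\sigma_j\sum_\pm\phi(\zeta_j^\pm).
$$
This is smooth through $\varepsilon=0$, where it equals $-2a_jq_j\cdot\nabla\phi(p_j)$.

Substitution gives $b=-\varepsilon^2\sum_j\Lambda_jP$ and
$$
H=\sum_j\Big[-2\varepsilon^2a_j\,q_j\cdot e_2+(\varepsilon^2a_j^2-\varepsilon^8\sigma_j^2)\log(2\varepsilon|q_j|)+2\varepsilon^4\sigma_jy_j\Big]+\varepsilon^4H_1,
$$
where
$$
H_1=\frac12\sum_{j\ne l}(\Lambda_j\otimes\Lambda_l)G+\frac12\sum_j(\Lambda_j\otimes\Lambda_j)R+\frac12\sum_{j,\pm}(a_j\mp\varepsilon^3\sigma_j)^2\,\frac{\log|1+\varepsilon^2W_u'(\zeta_j^\pm)|}{\varepsilon^2}.
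$$
The function $H_1$ is smooth through $\varepsilon=0$. There it is independent of $\sigma$, and its last term equals $\sum_ja_j^2\tilde u_\beta(p_j)$.

We have $\nabla_{q_j}H=\varepsilon(\mathcal F_j^+-\mathcal F_j^-)$ and $\nabla_{p_j}H=\mathcal F_j^++\mathcal F_j^-$. Divide (5) and $\nabla_{q_j}H$ by $\varepsilon^2$, and divide $\nabla_{p_j}H$ by $\varepsilon^4$. The resulting system is smooth through $\varepsilon=0$. With $b^0=-\sum_j\Lambda_jP$, at $\varepsilon=0$ it reads
$$
-2a_je_2+a_j^2\frac{q_j}{|q_j|^2}=0,\qquad u=Lb^0,\qquad2\sigma_j+\partial_{y_j}H_1=0,\tag{15}
$$
$$
\mathcal Wb^0=0,\qquad\partial_{x_j}H_1=0\quad(1\le j\le n).\tag{16}
$$

The derivative of (15) in $(q,u,\sigma)$ is triangular and invertible, so we eliminate these unknowns. The first equation gives the Helmholtz pair $q_j=\frac12a_je_2$. With $\mu_j=a_j^2$, it follows that $\Lambda_j\phi=-\mu_j\partial_y\phi(p_j)$ and $b^0=\sum_j\mu_jb_{p_j}$.

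By (3) and the definition of $L$,
$$
\tilde u_\beta(p)=\sum_l\mu_lJ(p,p_l)-\frac1{2\pi}\operatorname{p.v.}\!\int\frac{\widehat{\Pi b^0}(\xi)\,s_\beta(\xi,y)e^{i\xi x}}{T(\xi)-\kappa}\,d\xi .
$$
The last term is smooth in $p$ and real-linear in $\mathcal Wb^0$. The term $(\Lambda_j\otimes\Lambda_j)R$ does not depend on $x_j$, and $\partial_xJ(p,p')=0$ when $x=x'$. So, taking the derivative at fixed $u$ and then substituting,
$$
\partial_{x_j}H_1=\sum_{l\ne j}\mu_j\mu_l\,\partial_xK(p_j,p_l)+A_j\mathcal Wb^0=\partial_{x_j}E+A_j\mathcal Wb^0 .
$$
Here $A_j$ is a real-linear form depending smoothly on $(p,\mu)$.

Thus (16) is the map (7) multiplied by an invertible matrix. A balanced configuration therefore gives a regular zero at $\varepsilon=0$, and this zero continues to small $\varepsilon$. ∎

## 5. From point vortices to smooth vorticity

Replacing point vortices by small, nearly radial cores is a well-established idea; see for instance [1, 18, 20]. We prove the version we need.

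### The core

Let $\mathbb D=\{|w|\le2\}$ and $\Gamma\rho(w)=-\int_{\mathbb D}\log|w-w'|\,\rho(w')\,dw'$. Given a smooth function $f$, put $\rho_v=f(v)/2\pi$. Define a smooth map of $C(\mathbb D)\times\mathbb R\times\mathbb R^2$ into itself by
$$
\mathcal C(v,\lambda_0,\lambda)=\Big(v-\Gamma\rho_v-\lambda_0-\lambda\cdot w,\ \int\rho_v-1,\ \int w\rho_v\Big).
$$

**Lemma 4.** There are $f\in C^\infty(\mathbb R)$, with $f\ge0$ and $f=0$ on $(-\infty,0]$, and a smooth radial function $\Phi$, with $\Phi=-\log|w|$ for $|w|\ge1$, such that $\mathcal C(\Phi,0,0)=0$ and $D\mathcal C(\Phi,0,0)$ is invertible.

*Proof.* Let $f_0(t)=e^{-1/t}$ for $t>0$ and $f_0(t)=0$ otherwise. Let $F_0(t)=\int_0^tf_0$. For $a>0$ solve
$$(r\Phi_a')'=-rf_0(\Phi_a),\qquad\Phi_a(0)=a,\qquad\Phi_a'(0)=0.$$
For $r>0$ the function $r\Phi_a'$ is negative and nonincreasing. So $\Phi_a$ vanishes at some $r_a$, and $\Phi_a=-m(a)\log(r/r_a)$ for $r\ge r_a$. The function $m$ is positive and smooth.

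Multiply the equation by $r\Phi_a'$, integrate, and use $F_0(t)\le tf_0(t)$. This gives
$$\tfrac12m(a)^2=2\int_0^{r_a}rF_0(\Phi_a)\,dr\le2a\,m(a).$$
Hence $m(a)\to0$ as $a\to0$, and we can fix $a$ with $m'(a)\ne0$. Put
$$\Phi(r)=\frac{\Phi_a(r_ar)}{m(a)},\qquad f(t)=\frac{r_a^2f_0(m(a)t)}{m(a)}.$$
Then $-\Delta\Phi=f(\Phi)$, and $\mathcal C(\Phi,0,0)=0$ by Newton's theorem.

The derivative is the identity plus a compact operator, so it suffices to prove injectivity. Let $(v,\lambda_0,\lambda)$ be in its kernel. Extend $v$ to $\mathbb R^2$ by
$$v=\Gamma\big(f'(\Phi)v/2\pi\big)+\lambda_0+\lambda\cdot w.$$
Then $v$ is smooth and $\Delta v+f'(\Phi)v=0$. The two moment conditions give $v=\lambda_0+\lambda\cdot w+O(|w|^{-2})$ at infinity.

Consider the angular Fourier modes $v_l(r)$. For each $l$, the solutions of the radial equation that are regular at $0$ form a one-dimensional space.

* For $l=0$, this space is spanned by $(\partial_a\Phi_a)(r_ar)$, which is unbounded because $m'(a)\ne0$. So $v_0=0$ and $\lambda_0=0$.
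* For $|l|=1$, it is spanned by $\Phi'$, which equals $-1/r$ for $r\ge1$. Comparing with the expansion at infinity gives $v_{\pm1}=0$ and $\lambda=0$.
* For $|l|\ge2$, note that $\Phi'<0$ for $r>0$ and $\Phi''(0)<0$. The quotient $\phi=v_l/\Phi'$ therefore tends to zero at $0$ and at $\infty$. It satisfies $(r\Phi'^2\phi')'=(l^2-1)\Phi'^2\phi/r$. Its real and imaginary parts vanish by the maximum principle. ∎

### Smooth waves

Let $\mathcal S$ be the set of surfaces of solitary waves with $Q\ge0$, and define the set of limiting shapes
$$\mathcal P=\{u\in H^2:\operatorname{dist}_{H^2}(u,t^{-1}\mathcal S)\to0\text{ as }t\to0^+\}.$$
By the triangle inequality, $\mathcal P$ is closed in $H^2$.

**Proposition 5.** For every balanced configuration, $L\sum_j\mu_jb_{p_j}\in\mathcal P$.

*Proof.* **Step 1: the system.** Fix a small $\varepsilon$ and work near the zero given by Proposition 3. Add unknowns $(v_\nu,\lambda_{0\nu},\lambda_\nu)$ near $(\Phi,0,0)$, and a small parameter $\delta$. The functions $\rho_\nu=\rho_{v_\nu}$ are supported in $\{|w|\le3/2\}$. Put
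$$
z_\nu=Z(\zeta_\nu),\qquad G_U(z,z')=G(Z^{-1}z,Z^{-1}z'),\qquad R_U=G_U+\log|z-z'|.
$$
By the implicit function theorem, $Z^{-1}(z)$ is jointly smooth in $(U,z)$ at interior points. The function $R_U$ is also jointly smooth, because
$$
R_U(Z\zeta,Z\zeta')=R(\zeta,\zeta')+\log\Big|\int_0^1Z'(\zeta'+t(\zeta-\zeta'))\,dt\Big|.\tag{17}
$$
For $z$ near $z_\nu$ define
$$
h_\nu(z)=\operatorname{Im}Z^{-1}(z)+\sum_{\nu'\ne\nu}\gamma_{\nu'}\!\int G_U(z,z_{\nu'}+\delta w)\rho_{\nu'}\,dw+\gamma_\nu\!\int R_U(z,z_\nu+\delta w)\rho_\nu\,dw .
$$
Replace the earlier $b$ and $\mathcal F_\nu$ by
$$
b=-\sum_\nu\gamma_\nu\int P\big(\cdot,Z^{-1}(z_\nu+\delta w)\big)\rho_\nu\,dw,
$$
$$
\mathcal F_\nu=\overline{Z'(\zeta_\nu)}\,\mathfrak f_\nu,\qquad\mathfrak f_\nu=\gamma_\nu\int(\nabla h_\nu)(z_\nu+\delta w)\rho_\nu\,dw .
$$
Here gradients are regarded as complex numbers. We solve (5) and (14) together with
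$$
\mathcal C(v_\nu,\lambda_{0\nu},\lambda_\nu)=\Big(\frac{h_\nu(z_\nu+\delta\,\cdot)-h_\nu(z_\nu)}{\gamma_\nu},\,0,\,0\Big).\tag{18}
$$

This system is smooth through $\delta=0$. At $\delta=0$, Lemma 4 lets us eliminate the new unknowns, which equal $(\Phi,0,0)$. Then $b$ reduces to (13), and
$$\mathcal F_\nu=\gamma_\nu\nabla(h_\nu\circ Z)(\zeta_\nu)=\nabla_{\zeta_\nu}H.$$
The last equality holds because the logarithm in (17) has $\zeta$-gradient $\frac12\nabla\log|Z'|$ on the diagonal.

So at $\delta=0$ we have the regular zero of Proposition 3. It continues to small $\delta>0$, for which the discs $z_\nu+\delta\mathbb D$ are disjoint and lie in $\Omega$.

**Step 2: the flow.** Define
$$\psi(z)=\operatorname{Im}Z^{-1}(z)+\sum_\nu\gamma_\nu\int G_U(z,z_\nu+\delta w)\rho_\nu\,dw .$$
It satisfies the boundary conditions in (1), since (5) implies (4). Its vorticity vanishes outside the discs. On the $\nu$-th disc, with $z=z_\nu+\delta w$,
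$$
\omega=\gamma_\nu\delta^{-2}f(v_\nu(w)),\qquad\psi=\gamma_\nu\big(\Gamma\rho_\nu(w)-\log\delta\big)+h_\nu(z).\tag{19}
$$
The function $h_\nu$ is harmonic. By (18) and interior elliptic regularity, $v_\nu$ is smooth, and so $\omega\in C_c^\infty(\Omega)$.

Next we show that the surface is smooth. We have $b\in H^\infty$, and $b$ and $U$ are uniformly small. If $U\in H^m$ with $m\ge2$, then (4) gives $\log|Z'|\in H^m(\mathbb R)$. The function $\log Z'$ is holomorphic, uniformly in $L^2$ on horizontal lines, and real on the bed. Hence on $\mathbb R$ its imaginary part is obtained from its real part by the bounded multiplier $i\tanh d\xi$, or $i\operatorname{sgn}\xi$ if $d=\infty$. It follows that $Z'-1\in H^m$, so $U\in H^{m+1}$. By induction, $\eta\in H^\infty$ and $\psi\in C^\infty(\overline\Omega)$.

Finally, $(\psi-y)\circ Z$ is the Green potential of a smooth compactly supported function, minus $\tilde U$. Both terms have square-integrable gradients that tend to zero at infinity. This gives the last line of (1).

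**Step 3: all forces vanish.** By antisymmetry of the kernel, $\int\rho_\nu\nabla\Gamma\rho_\nu=0$. So (19) gives
$$\int_{z_\nu+\delta\mathbb D}\omega\nabla\psi=2\pi\mathfrak f_\nu.\tag{20}$$

Let $\phi=\psi-y$ and $\mathbf A=\phi_x\nabla\phi-\frac12|\nabla\phi|^2e_1$. Then $\mathbf A\in L^1(\Omega)$ and $\operatorname{div}\mathbf A=-\omega\psi_x$. The normal component of $\mathbf A$ vanishes on the bed. On the surface $\nabla\psi$ is normal, so
$$\mathbf A\cdot\mathbf n\,ds=\tfrac12(|\nabla\psi|^2-1)\,n_1\,ds=\kappa\eta\eta'\,dx .$$
The divergence theorem, with a cutoff tending to $1$, gives $\int_\Omega\omega\psi_x=0$. That is, $\sum_\nu\operatorname{Re}\mathfrak f_\nu=0$.

By (14), $\mathfrak f_j^\pm=0$ for $j\ge1$, and $\mathcal F_0^+=\mathcal F_0^-$ is a real number $t_0$. Therefore
$$t_0\sum_\pm\operatorname{Re}\frac1{\overline{Z'(\zeta_0^\pm)}}=0.$$
Since $|Z'-1|\le\frac12$, the sum is positive. So $t_0=0$ and every $\mathfrak f_\nu$ vanishes.

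**Step 4: the Euler equations.** By (18) and (19),
$$\gamma_\nu v_\nu(w)=\psi(z_\nu+\delta w)+\gamma_\nu\lambda_\nu\cdot w+\text{const}.$$
Take the gradient, multiply by $\rho_\nu$ and integrate. Let $F(t)=\int_0^tf$. The left side gives zero, because $2\pi\rho_\nu\nabla v_\nu=\nabla F(v_\nu)$ and $F(v_\nu)$ has compact support. The $\psi$ term gives zero by (20) and Step 3. Since $\int\rho_\nu=1$, we get $\lambda_\nu=0$.

Hence $\omega\nabla\psi=\nabla Q$, where $Q=\gamma_\nu^2\delta^{-2}F(v_\nu)\ge0$ on the $\nu$-th disc and $Q=0$ elsewhere. We have constructed a solitary wave.

**Step 5: the limit.** Choose $\delta=\delta(\varepsilon)$ so small that $\varepsilon^{-2}U$ still converges in $X$ to $u=L\sum_j\mu_jb_{p_j}$. The change of variable $x(\alpha)=\operatorname{Re}Z(\alpha)$ satisfies $x(0)=0$, $x'\to1$ uniformly, and $x''\to0$ in $L^2$. Composition with $x^{-1}$ therefore converges strongly to the identity on $L^2$. By (2) and the chain rule, $\varepsilon^{-2}\eta\to u$ in $H^2$. Take $t=\varepsilon^2$. ∎

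## 6. Proofs of the theorems

Fix $y_0\in(-d,0)$.

**Lemma 6.** Let $\varrho\in C_c(\mathbb R)$ be nonnegative. In the resonant case assume also that $\hat\varrho(k)=0$. Then the function $u_\varrho$ defined by
$$\hat u_\varrho(\xi)=\frac{2\pi s_\beta(\xi,y_0)\hat\varrho(\xi)}{T(\xi)-\kappa}$$
belongs to $\mathcal P$.

*Proof.* The map $p\mapsto Lb_p\in X$ is continuous. Hence $\mu\mapsto\int Lb_p\,d\mu(p)$ sends weakly convergent sequences of measures on a compact subset of $S$ to norm convergent sequences. By (3), it sends $\varrho\,dx\otimes\delta_{y_0}$ to $u_\varrho$. By Propositions 2 and 5, and since $\mathcal P$ is closed, it suffices to approximate this measure weakly by measures $\sum M_m^*\delta_{V_m}$ that satisfy the hypotheses of Proposition 2.

For small $\ell$ put $V_m=m\ell+iy_0$ for even $m$, and $V_m=m\ell+i(y_0+\ell/\sqrt3)$ for odd $m$. Let $m\ell$ range over a fixed compact interval containing $\operatorname{supp}\varrho$. With the positive masses
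$$M_m^*=\ell\varrho(m\ell)+\ell^2,$$
the measures converge weakly to $\varrho\,dx\otimes\delta_{y_0}$ as $\ell\to0$. This settles the nonresonant case.

In the resonant case, let the interval also contain $[0,2\pi/k]$, and take $\ell=\pi/(4kn')$ with integers $n'\to\infty$. The points $x+iy_0$ with $kx=0,\frac\pi2,\pi,\frac{3\pi}2$ are then vertices. By (3), their wakes are a fixed positive multiple of $1,-i,-1,i$. In particular the map in Proposition 2 is onto.

The total wake tends to $2\pi s_\beta(k,y_0)\hat\varrho(k)=0$. So we can make it exactly zero by adding nonnegative masses of size $o(1)$ at these four vertices. ∎

**Proof of Theorem B.** In the resonant case let $\mathcal D=\partial_x^2+k^2$. Otherwise let $\mathcal D$ be the identity. Write $\mathcal D(\xi)$ for its symbol, and let $\mathcal M$ be the multiplier with symbol
$$\mathcal M(\xi)=\frac{2\pi\,\mathcal D(\xi)\,s_\beta(\xi,y_0)}{T(\xi)-\kappa}.$$
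This symbol is real, even, bounded, Lipschitz near $0$, and nonzero for $\xi\ne0$. Moreover $\mathcal M(0)=0$ if $d=\infty$.

Thus $\mathcal M$ is self-adjoint and injective on $H^2$, so it has dense range. Given $\theta>0$, choose a real $\phi\in C_c^\infty$ with $\|\mathcal M\phi-h\|_{H^2}<\theta/2$.

For $|x|\le1$ we have $\chi_1''=8(1-x^2)^2(7x^2-1)\ge-11\chi_1$. Hence $\chi_r''\ge-11r^{-2}\chi_r$ on $\mathbb R$. So there is $c_0>0$ such that $\mathcal D\chi_r\ge c_0\chi_r$ for all large $r$. For large $r$ we also have $\chi_r\ge\frac12$ on $\operatorname{supp}\phi$.

With $A_0=2\|\mathcal D\phi\|_\infty/c_0$, the function
$$\varrho=\mathcal D(\phi+A_0\chi_r)$$
is therefore continuous, compactly supported and nonnegative. In the resonant case $\hat\varrho(k)=0$, because $\mathcal D(k)=0$. By Lemma 6,
$$u_\varrho=\mathcal M\phi+A_0\mathcal M\chi_r\in\mathcal P .$$

Since $|\mathcal M(\xi)-\mathcal M(0)|\le C\min(|\xi|,1)$,
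$$\|\mathcal M\chi_r-\mathcal M(0)\chi_r\|_{H^2}\le C\big(\|\chi_r'\|_{L^2}+\|\chi_r''\|_{L^2}\big)=O(r^{-1/2}).$$
Put $A=A_0\mathcal M(0)$. Then $\|u_\varrho-h-A\chi_r\|_{H^2}<\theta$ for all large $r$, which proves part 2.

If $d=\infty$, then $A=0$. The closed set $\mathcal P$ is then dense, so $\mathcal P=H^2$. This is part 1. ∎

**Proof of Theorem A.** Suppose $c^2\ne gd$. Choose $h\in C_c^\infty$ with $\max h'=2$ and $\min h'=-1$. Since $\|\chi_r'\|_\infty\to0$ as $r\to\infty$, Theorem B gives waves with $Q\ge0$, with $\|\eta\|_{H^2}$ arbitrarily small, and with
$$\|t^{-1}\eta'-h'\|_\infty<\tfrac14.$$
For these waves $\sup\eta'>-\inf\eta'$. A function that is even about some point has $\sup\eta'=-\inf\eta'$. So these waves are nontrivial and have no axis of symmetry.

Now suppose $c^2=gd$, so that $d<\infty$ and $\kappa d=1$. We use a version of Starr's identity [21]. Take any solitary wave with $Q\ge0$. Put $\mathbf u=(u_1,u_2)=(\psi_y,-\psi_x)$ and $\mathsf p=\frac12(1-|\mathbf u|^2)-Q$. Then $\operatorname{div}(\mathbf u\otimes\mathbf u)+\nabla\mathsf p=0$, and on the surface $u_2=u_1\eta'$ and $\mathsf p=\kappa\eta$.

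Integrate the horizontal equation in $y$, and evaluate the constant of integration at infinity. This gives
$$\int_{-d}^\eta(u_1^2+\mathsf p)\,dy=d+\tfrac12\kappa\eta^2 .$$
Integrating the vertical equation against $y+d$ gives
$$
\int_{-d}^\eta(u_2^2+\mathsf p)\,dy=\kappa\eta(\eta+d)+\mathcal I'(x),\qquad\mathcal I(x)=\int_{-d}^\eta(y+d)u_1u_2\,dy .
$$
Add these identities and use $|\mathbf u|^2+2\mathsf p=1-2Q$:
$$(1-\kappa d)\eta=\tfrac32\kappa\eta^2+2\int_{-d}^\eta Q\,dy+\mathcal I'(x).$$
The left side is zero, and $\mathcal I\to0$ as $x\to\pm\infty$. Integrating in $x$ and using $Q\ge0$ gives $\eta\equiv0$. ∎

## References

For general background, see the survey [8].

1. D. Cao, Z. Liu, J. Wei, *Regularization of point vortices pairs for the Euler equation in dimension two*, Arch. Ration. Mech. Anal. 212 (2014).
2. R. M. Chen, S. Walsh, M. H. Wheeler, *Existence, nonexistence, and asymptotics of deep water solitary waves with localized vorticity*, arXiv:1706.00147.
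3. R. M. Chen, K. Varholm, S. Walsh, M. H. Wheeler, *Vortex-carrying solitary gravity waves of large amplitude*, arXiv:2404.08074.
4. W. Craig, P. Sternberg, *Symmetry of solitary waves*, Comm. Partial Differential Equations 13 (1988).
5. D. G. Crowdy, *Exact solutions for steadily travelling water waves with submerged point vortices*, J. Fluid Mech. 954 (2023).
6. L. Du, C. Zou, *Capillary-gravity water waves with compactly supported vorticity I, II*, arXiv:2610.39149 and arXiv:2610.39163.
7. M. Ehrnström, S. Walsh, C. Zeng, *Smooth stationary water waves with exponentially localized vorticity*, J. Eur. Math. Soc. 25 (2023).
8. S. V. Haziot, V. M. Hur, W. A. Strauss, J. F. Toland, E. Wahlén, S. Walsh, M. H. Wheeler, *Traveling water waves — the ebb and flow of two centuries*, Quart. Appl. Math. 80 (2022).
9. V. M. Hur, *Symmetry of solitary water waves with vorticity*, Math. Res. Lett. 15 (2008).
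10. V. M. Hur, *No solitary waves exist on 2D deep water*, Nonlinearity 25 (2012).
11. M. Ifrim, D. Tataru, *No solitary waves in 2D gravity and capillary waves in deep water*, Nonlinearity 33 (2020).
12. V. Kozlov, E. Lokharu, *Small-amplitude steady water waves with critical layers: non-symmetric waves*, J. Differential Equations 267 (2019).
13. V. Kozlov, E. Lokharu, M. H. Wheeler, *Nonexistence of subcritical solitary waves*, arXiv:2001.10447.
14. H. Le, *On the existence and instability of solitary water waves with a finite dipole*, SIAM J. Math. Anal. 51 (2019).
15. C. C. Lin, *On the motion of vortices in two dimensions I, II*, Proc. Natl. Acad. Sci. USA 27 (1941).
16. E. Lokharu, D. Nilsson, *Nonexistence of fully localized three-dimensional solitary gravity waves*, arXiv:2612.05401.
17. J. Rowan, L. Wan, *Two dimensional solitary water waves with constant vorticity, Part I: the deep gravity case*, arXiv:2305.04483.
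18. J. Shatah, S. Walsh, C. Zeng, *Travelling water waves with compactly supported vorticity*, Nonlinearity 26 (2013).
19. G. Slease, S. Walsh, R. Zhong, *Existence and stability of capillary-gravity wave-borne vortices*, arXiv:2609.29791.
20. D. Smets, J. Van Schaftingen, *Desingularization of vortices for the Euler equation*, Arch. Ration. Mech. Anal. 198 (2010).
21. V. P. Starr, *Momentum and energy integrals for gravity waves of finite height*, J. Marine Res. 6 (1947).
22. K. Varholm, *Solitary gravity-capillary water waves with point vortices*, Discrete Contin. Dyn. Syst. 36 (2016).
23. Y. Wang, S. Yan, M. Zhou, *Asymmetric periodic water waves in finite depth*, arXiv:2609.08150.
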